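\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\ol}[1]{\overline{#1}}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\ord}{ord}

\title{Fourier--Mukai partners and the degree of irrationality of K3 surfaces}
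\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that derived equivalent K3 surfaces need not have the same degree of irrationality, and that the discrepancy is unbounded. A double cover of the plane can have Fourier--Mukai partners of arbitrarily large degree of irrationality, and one derived equivalence class can realize arbitrarily many different values. The fibering gonality and the Konno invariant also fail to be derived invariants by an unbounded amount.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Mukai and Orlov \cite{Muk87, Orl97}, two complex projective K3 surfaces have equivalent derived categories exactly when their transcendental lattices are Hodge isometric. Such surfaces are called Fourier--Mukai partners, and each is a fine moduli space of stable sheaves on the other. Their Picard lattices lie in the same genus but may differ: Oguiso \cite{Ogu02} found arbitrarily many partners with pairwise non-isometric Picard lattices, and a general count is given in \cite{HLOY04}.

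This paper compares the birational complexity of partners. The \emph{degree of irrationality} $\irr(X)$ of a surface $X$ is the smallest degree of a dominant rational map $X \dashrightarrow \P^2$. Bastianelli--De Poi--Ein--Lazarsfeld--Ullery \cite[\S4]{BDELU17} ask what derived categories can say about invariants of this kind. A concrete form of the problem, which to our knowledge is due to Hassett, is whether derived equivalent K3 surfaces have the same degree of irrationality. We answer this in the negative, in a strong form.

\begin{theorem}\label{thm:main}
For every $N \geq 2$, there exist pairwise derived equivalent complex projective K3 surfaces $X_1, \ldots, X_N$ of Picard rank two such that
\[ 2 = \irr(X_1) < \irr(X_2) < \cdots < \irr(X_N). \]
\end{theorem}

\noindent In particular, no function of $\irr(X)$ bounds the degree of irrationality of the partners of $X$. The Picard lattices of the $X_k$ are explicit (see \S\ref{section:partners}). Similar examples occur throughout the moduli space $\Fc_g$ of polarized K3 surfaces of genus $g$.

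\begin{corollary}\label{cor:dense}
Fix $g \geq 2$ and $N \geq 2$. The pairs $(X,L) \in \Fc_g$ such that $\irr(X) \leq 2g-2$, while some Fourier--Mukai partner $X'$ of $X$ has $\irr(X') > N$, are Zariski dense in $\Fc_g$.
\end{corollary}

Most of the work lies in bounding $\irr$ from below. Upper bounds for K3 surfaces are given in \cite{Sta17, MR25}, and maps of degree two are detected by the Picard lattice \cite[Theorem 4.8]{BCCD26}. Maps of higher degree need not be Galois, and the usual arguments based on positivity of the canonical bundle do not apply; see \cite[\S1.2]{CM25}. We use the following obstruction, in which
\[ m(X) := \min \{\, |v^2| : 0 \neq v \in \Pic X \,\}. \]

\begin{theorem}\label{thm:bound}
If a projective K3 surface $X$ admits a dominant rational map of degree $d \geq 2$ to any surface, then $m(X) \leq (5d)^{20}$.
\end{theorem}

\noindent We have not tried to optimize the exponent. In Picard rank one the inequality gives the unboundedness predicted in \cite[Conjecture 4.2]{BDELU17}. We need it in Picard rank two, where $m(X)$ can vary widely within a genus of lattices.

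The proof applies the Hodge index theorem to ramification curves on the Galois closure of the map. The idea of using the index theorem on fiber products of covers appears in Kulikov's work on Chisini's conjecture \cite{Kul99}. Here there is no control on the singularities of the branch curve. We therefore work on all birational models at once, as in \cite{BFJ08, Can11}, and we estimate self-intersection numbers by a Lefschetz trace.

The same examples handle two other measures of irrationality. Among all rational maps $X \dashrightarrow \P^1$ with irreducible general fiber, the least gonality of a general fiber is the \emph{fibering gonality} of $X$, and the least geometric genus is the \emph{Konno invariant} \cite{EL20}.

\begin{corollary}\label{cor:fibering}
For every $N$, there is a K3 surface whose fibering gonality and Konno invariant are at most $2$, and which has a Fourier--Mukai partner for which both exceed $N$.
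\end{corollary}

\subsection*{Outline}
Background on K3 surfaces and on divisor classes is gathered in \S\ref{section:prelims}. In \S\ref{section:nef} we study nef classes pulled back under a rational map. In \S\ref{section:descent} we show how to lower the canonical degree of such a class, and deduce Theorem~\ref{thm:bound}. Theorem~\ref{thm:main} and Corollary~\ref{cor:dense} are proved in \S\ref{section:partners}, and Corollary~\ref{cor:fibering} in \S\ref{section:pencils}.

\subsection*{AI Disclosure}
This paper was written by an AI model.

\section{Preliminaries}\label{section:prelims}

All varieties are complex, K3 surfaces are projective, and curves are reduced and irreducible.

\subsection{Lattices and K3 surfaces}

We will use two standard results.

\begin{proposition}[{\cite{SD74}, \cite[Chapter 2]{Huy16}}]\label{prop:SD}
An ample line bundle on a K3 surface $X$ is basepoint-free unless $X$ contains a smooth curve of genus one. In particular, it is basepoint-free if $m(X) > 0$.
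\end{proposition}

\begin{proposition}[{\cite{Nik79, Muk87, Orl97}}]\label{prop:partner}
Let $X$ be a K3 surface, and let $\Lambda$ be an even lattice with the same signature and discriminant quadratic form as $\Pic X$. Then $X$ has a Fourier--Mukai partner $X'$ with $\Pic X' \cong \Lambda$.
\end{proposition}

\noindent Indeed, gluing $\Lambda$ to the transcendental lattice $T(X)$ gives an even unimodular lattice of signature $(3,19)$. Surjectivity of the period map produces $X'$ with $\Pic X' \cong \Lambda$ and $T(X')$ Hodge isometric to $T(X)$.

\begin{lemma}\label{lem:aut}
If $m(X) \geq 30$, then $X$ has no nontrivial automorphism of finite order.
\end{lemma}

\begin{proof}
Since $\Pic X$ has no nonzero isotropic vector, its rank is at most $4$ by Meyer's theorem. Suppose $\sigma \in \Aut(X)$ has prime order $p$. A nontrivial symplectic automorphism of finite order forces Picard rank at least $9$ \cite[Chapter 15]{Huy16}. So $\sigma$ multiplies the $2$-form by a primitive $p$-th root of unity, and the invariant lattice $\Lambda = H^2(X,\Z)^\sigma$ lies in $\Pic X$. It contains an ample class, so its rank $s$ satisfies $1 \leq s \leq 4$. Also $p-1 \leq 22-s$, so $p \leq 19$.

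Every element of $\Lambda^\vee$ is the orthogonal projection $\frac1p \sum_k \sigma^k x$ of some $x \in H^2(X,\Z)$. Hence $p\Lambda^\vee \subset \Lambda$ and $|\det \Lambda| \leq p^s$. Hermite's inequality, which is valid for indefinite anisotropic lattices, gives
\[ m(X) \leq (4/3)^{(s-1)/2}\,|\det\Lambda|^{1/s} \leq (4/3)^{3/2} \cdot 19 < 30. \qedhere \]
\end{proof}

\subsection{Divisor classes on all models}

A \emph{model} of a surface $S$ is a smooth projective surface $S'$ with function field $\C(S)$. Let $\Nc(S)$ be the direct limit of the spaces $\NS(S')_\R$ under pullback. A class \emph{lives on} $S'$ if it lies in $\NS(S')_\R$. Intersection numbers and nefness are well defined on $\Nc(S)$.

By the Hodge index theorem, the orthogonal complement of a class of positive square is negative definite. It follows that nef classes $a, b, u$ with $u^2 = 1$ satisfy
\begin{equation}\label{eq:hodge}
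\sqrt{a^2\, b^2} \;\leq\; a \cdot b \;\leq\; 2\,(a \cdot u)(b \cdot u).
\end{equation}
For the second inequality, apply Cauchy--Schwarz to the components of $a$ and $b$ in $u^\perp$.

A \emph{prime divisor} of $\C(S)$ is a curve $\Gamma$ on some model, identified with its strict transforms. For $\alpha \in \Nc(S)$, we write $\deg_\Gamma \alpha$ for the degree of $\alpha$ on $\Gamma$, computed on any model on which $\alpha$ lives and $\Gamma$ is a curve. It vanishes if $\alpha$ lives on a model on which $\Gamma$ is not a curve. Finally, the \emph{canonical degree}
\[ \kappa_S(\alpha) := K_{S'} \cdot \alpha \]
does not depend on the choice of a model $S'$ on which $\alpha$ lives, and it is linear in $\alpha$.

\section{Nef classes pulled back under an indecomposable map}\label{section:nef}

In this section and the next, $X$ is a K3 surface with $m := m(X) \geq 30$, and $f \colon X \dashrightarrow Y$ is a dominant rational map of degree $d \geq 2$. We assume that $f$ is \emph{indecomposable}, meaning that no field lies strictly between $\C(Y)$ and $\C(X)$. Every model of $X$ is an iterated blow-up of $X$. A prime divisor of $\C(X)$ that is not a curve on $X$ will be called \emph{exceptional}.

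\subsection{The Galois closure and ramification}

Let $\C(Z)$ be the Galois closure of $\C(X)/\C(Y)$, with group $G$. Let $\Omega$ be the set of the $d$ embeddings of $\C(X)$ in $\C(Z)$ over $\C(Y)$. The group $G$ acts faithfully and primitively on $\Omega$. Each $i \in \Omega$ gives a rational map $p_i \colon Z \dashrightarrow X$ of degree $\nu = |G|/d$, and we put $\alpha_i = p_i^*\alpha$ for $\alpha \in \Nc(X)$.

We divide the intersection form of $\Nc(Z)$ by $\nu$, so that each map $\alpha \mapsto \alpha_i$ preserves intersection numbers. We regard $\Nc(Y)$ as a subspace of both $\Nc(X)$ and $\Nc(Z)$ and give it the induced form, which is $d$ times the one computed on models of $Y$.

For $\alpha \in \Nc(X)$, the average
\[ \ol{\alpha} := \frac1d \sum_{i \in \Omega} \alpha_i \]
belongs to $\Nc(Y)$. Indeed, it is an invariant class on some $G$-equivariant model $W$ of $Z$, so it is pulled back from the $\Q$-factorial surface $W/G$. It is nef if $\alpha$ is, and $\ol\alpha \cdot H = \alpha \cdot H$ for all $H \in \Nc(Y)$. Define three linear functions on $\Nc(X)$ by
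\[ \kappa(\alpha) := \kappa_X(\alpha), \qquad \lambda(\alpha) := d\,\kappa_Y(\ol\alpha), \qquad r(\alpha) := \kappa(\alpha) - \lambda(\alpha), \]
where $\kappa_Y$ is computed on a model of $Y$. For a prime divisor $\Gamma$ of $\C(X)$, let $e(\Gamma)$ be its ramification index over $\C(Y)$.

\begin{lemma}\label{lem:ram}
If $\alpha \in \Nc(X)$ is nef, then
\[ 0 \leq \sum_\Gamma (e(\Gamma)-1) \deg_\Gamma \alpha \leq r(\alpha), \]
where $\Gamma$ runs over the prime divisors of $\C(X)$. The second inequality is an equality if $\alpha \in \Nc(Y)$.
\end{lemma}

\begin{proof}
Represent $f$ by a morphism of models $f' \colon X' \to Y'$ such that $\alpha$ lives on $X'$ and $\ol\alpha$ lives on $Y'$. Write $K_{X'} = f'^*K_{Y'} + R$, where $R$ is the effective ramification divisor. Since $f'^*K_{Y'} \cdot \alpha = f'^*K_{Y'} \cdot \ol\alpha = \lambda(\alpha)$, we have $r(\alpha) = R \cdot \alpha$.

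We can choose the models so that any given finite set of prime divisors consists of curves on $X'$ not contracted by $f'$. Such a curve $\Gamma$ has coefficient $e(\Gamma)-1$ in $R$, which proves the inequality. If $\alpha \in \Nc(Y)$, then $\deg_\Gamma \alpha = 0$ unless $\Gamma$ is a curve on $X'$ not contracted by $f'$, so equality holds.
\end{proof}

\subsection{Unit classes}

\begin{definition}
A \emph{unit class} is a nef class $U \in \Nc(Y)$ with $U^2 = 1$. We set $\beta(U) := 1 + \kappa(U)$.
\end{definition}

Unit classes exist, since one can rescale an ample class. A unit class lives on an iterated blow-up of $X$, where it takes the form
\begin{equation}\label{eq:U}
U = h - \sum_k \mu_k E_k .
\end{equation}
Here $h \in \NS(X)_\R$ is nef, the $E_k$ are the total transforms of the exceptional curves, and $\mu_k = U \cdot E_k \geq 0$. As $K_X = 0$,
\[ \kappa(U) = \sum_k \mu_k \qquad\text{and}\qquad U \cdot h = h^2 = 1 + \sum_k \mu_k^2 \leq \beta(U)^2 . \]
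The next lemma says that if $\beta(U)$ is small compared with $m$, then $U$ distinguishes curves on $X$ from exceptional divisors.

\begin{lemma}\label{lem:degrees}
Let $U$ be a unit class and let $\beta = \beta(U)$.
\begin{enumerate}[label=(\alph*)]
\item If $Q \neq 0$ is the class of a nef integral divisor on a model of $X$, then $U \cdot Q \geq \sqrt m/(2\beta)$.
\item If $C$ is a curve on $X$, then $\deg_C U \geq \sqrt m/(2\beta) - 2\beta$.
\item If $E$ is an exceptional prime divisor, then $\deg_E U \leq \beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The pushforward $q \in \Pic X$ of $Q$ is nef. It is nonzero, because a nonzero combination of exceptional curves has negative square. So $q^2 \geq m$, and \eqref{eq:hodge} gives
\[ \sqrt{m\,h^2} \leq q \cdot h = Q \cdot h \leq 2\,(Q \cdot U)\,h^2 . \]
Now use $h^2 \leq \beta^2$.

(b) Since $C^2 \geq -2$ and $|C^2| \geq m \geq 30$, we have $C^2 \geq m$. Let $n_k$ be the multiplicity of the strict transform of $C$ at the $k$-th point blown up in \eqref{eq:U}. The genus formula gives $\sum n_k(n_k-1) \leq C^2+2$. Put $s = (\sum \mu_k^2)^{1/2} \leq \kappa(U)$. By Cauchy--Schwarz,
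\[ \sum \mu_k n_k \leq \kappa(U) + \sum_{n_k \geq 1} \mu_k (n_k-1) \leq \kappa(U) + s\sqrt{C^2+2} \leq 2\beta + s\sqrt{C^2}. \]
On the other hand, $h \cdot C \geq \sqrt{1+s^2}\,\sqrt{C^2}$. Therefore
\[ \deg_C U = h \cdot C - \sum \mu_k n_k \geq \frac{\sqrt{C^2}}{\sqrt{1+s^2}+s} - 2\beta \geq \frac{\sqrt m}{2\beta} - 2\beta . \]

(c) If $E$ is a component of some $E_k$, then $\deg_E U \leq \mu_k$. Otherwise $\deg_E U = 0$.
\end{proof}

We also need to limit the negativity of the canonical class of $Y$.

\begin{lemma}\label{lem:psef}
Let $U$ be a unit class, and let $t$ be a real number with
\begin{equation}\label{eq:t}
t \geq 3\sqrt d \qquad\text{and}\qquad t \geq \frac{4d\,\beta(U)}{\sqrt m}.
\end{equation}
Then $-\lambda(\alpha) \leq t\,U \cdot \alpha$ for every nef $\alpha \in \Nc(X)$.
\end{lemma}

\begin{proof}
Let $Y'$ be a model of $Y$ on which $U$ and $\ol\alpha$ live, and let $A = tU \in \NS(Y')_\R$. It is enough to show that $K_{Y'}+A$ is pseudoeffective. Suppose it is not. Since $A$ is nef, the cone theorem provides a $K_{Y'}$-negative extremal ray on which $K_{Y'}+A$ is negative. If the ray is spanned by a $(-1)$-curve, contract it. The pushforward of $A$ is nef, its square does not decrease, and the adjoint class is still not pseudoeffective.

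After finitely many steps we reach a surface $Y_0$, with pushforward $A_0$ of $A$, of one of two kinds. In the first case, $Y_0 = \P^2$ and $A_0$ has degree less than $3$. This is impossible, because on $Y_0$ we have $A_0^2 \geq t^2/d \geq 9$. In the second case, $Y_0$ is a $\P^1$-bundle over a curve and $A_0$ has degree less than $2$ on a fiber. The pullback $Q \in \Nc(X)$ of the fiber class then satisfies $t\,U \cdot Q < 2d$. This contradicts Lemma~\ref{lem:degrees}(a) and \eqref{eq:t}.
\end{proof}

\section{Lowering the canonical degree}\label{section:descent}

The purpose of this section is to prove Theorem~\ref{thm:bound}. The main step replaces a unit class of large canonical degree by one of much smaller canonical degree.

\begin{proposition}\label{prop:descent}
Let $U$ be a unit class and let $t$ satisfy \eqref{eq:t}. Then there is a unit class $U'$ with
\[ \beta(U') \leq 5d^2 \sqrt{t^2 + 2t\,\beta(U)} . \]
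\end{proposition}

\begin{proof}
We will obtain $U'$ by averaging an adjoint class.

\medskip
\textbf{Step 1: the adjoint class.} In the notation of \eqref{eq:U}, put $a_k = t\mu_k$. If the $l$-th point is infinitely near to the $k$-th, then $E_k - E_l$ is effective, so $a_l \leq a_k$. We may therefore blow up only the points with $a_k > 1$. Let $\ell$ be their number and $\widetilde X$ the resulting surface. The pushforward of $tU$ to $\widetilde X$ is the nef class $H = th - \sum_{a_k>1} a_kE_k$. Set
\[ P := K_{\widetilde X} + H = th - \sum_{a_k>1} (a_k-1)E_k, \qquad V := P^2 . \]
The only curves on which $K_{\widetilde X}$ is negative are exceptional $(-1)$-curves. Each of these is some $E_k$ with $a_k>1$, and $P \cdot E_k = a_k - 1 > 0$. Hence $P$ is nef. We have
\[ H^2 = t^2 + \sum_{a_k \leq 1} a_k^2, \qquad V = H^2 + \sum_{a_k>1} (2a_k-1). \]
Since $t^2 \geq 9d \geq 18$, it follows that
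\begin{equation}\label{eq:V}
18 + \ell \;\leq\; H^2 + \ell \;\leq\; V \;\leq\; t^2 + 2t\,\beta(U).
\end{equation}
Moreover $V = K_{\widetilde X} \cdot P + H \cdot P = \kappa(P) + t\,U \cdot P$. Lemmas~\ref{lem:ram} and~\ref{lem:psef} now give
\begin{equation}\label{eq:rP}
\lambda(P) \leq \kappa(P) \leq V \qquad\text{and}\qquad r(P) \leq V .
\end{equation}

Choose a model $W$ of $Z$ on which $U$ and $\ol P$ live, and such that every $p_i \colon W \to \widetilde X$ is a morphism. After further blow-ups, we may assume that for all $i \neq j$ the scheme-theoretic preimage of the diagonal $\Delta \subset \widetilde X \times \widetilde X$ under $(p_i,p_j)$ is an effective divisor $S_{ij} = S_{ji}$, possibly zero.

\medskip
\textbf{Step 2: comparison with ramification.} We claim that for each $i \in \Omega$,
\begin{equation}\label{eq:S}
\sum_{j \neq i} S_{ij} \cdot P_i \leq V \qquad\text{and}\qquad \sum_{j \neq i} S_{ij} \cdot \ol P \geq r(\ol P).
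\end{equation}
Let $D$ be a curve on $W$. Let $\Gamma$ be the prime divisor of $\C(X)$ below $D$ with respect to $p_i$, and let $e'$ be the ramification index of $D$ over $\Gamma$. We first show that
\begin{equation}\label{eq:local}
\sum_{j \neq i} \ord_D S_{ij} \geq (e(\Gamma)-1)\,e', \quad\text{with equality if $\Gamma$ is a curve on $\widetilde X$.}
\end{equation}

Represent $f$ by a morphism of models $f' \colon X' \to Y'$, where $X'$ dominates $\widetilde X$ and $\Gamma$ is a curve on $X'$ not contracted by $f'$. Near a general point $w \in D$, each $p_j$ lifts to a morphism $p_j'$ to $X'$. In analytic coordinates at $p_i'(w)$ we have $\Gamma = \{z=0\}$ and $f'(x,z) = (x,z^{e})$, where $e = e(\Gamma)$. For general $w'$ near $w$, the points $p_j'(w')$ are the $d$ points of a fiber of $f'$. Hence exactly $e-1$ indices $j \neq i$ satisfy $p_j'(w) = p_i'(w)$, and for each of them
\[ p_j' = (x \circ p_i',\ \zeta \cdot z \circ p_i') \]
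for some $e$-th root of unity $\zeta \neq 1$. For these $j$, the ideal of the diagonal of $X'$ pulls back to $(z \circ p_i')$, which has order $e'$ along $D$. For the other $j$ it pulls back to the unit ideal at $w$.

The pullback of the ideal of $\Delta$ is contained in the pullback of the ideal of the diagonal of $X'$. The two agree at $w$ if $\Gamma$ is a curve on $\widetilde X$, because $X' \to \widetilde X$ is then an isomorphism over a general point of $\Gamma$. This proves \eqref{eq:local}.

Now let $\alpha$ be $P$ or $\ol P$, and let $\Gamma$ be a prime divisor with $\deg_\Gamma \alpha \neq 0$. Since $\alpha_i$ lives on $W$, every prime divisor $D$ of $\C(Z)$ above $\Gamma$ is a curve on $W$. The sum of $e'\,[\C(D):\C(\Gamma)]$ over these $D$ is $\nu$. So \eqref{eq:local} yields
\[ \sum_{j \neq i} S_{ij} \cdot \alpha_i \geq \sum_\Gamma (e(\Gamma)-1)\deg_\Gamma \alpha . \]
Equality holds for $\alpha = P$, because $P$ lives on $\widetilde X$. The claim \eqref{eq:S} follows from Lemma~\ref{lem:ram} and \eqref{eq:rP}.

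\medskip
\textbf{Step 3: the self-intersection of $S_{ij}$.} Fix $i \neq j$ and write $S = S_{ij}$. By \eqref{eq:S} and symmetry, both $S \cdot P_i$ and $S \cdot P_j$ lie in $[0,V]$. We claim that
\begin{equation}\label{eq:S2}
S^2 \geq -3V .
\end{equation}
We compute $\tau := \frac1\nu \int_W (p_i,p_j)^*[\Delta]$ in two ways. The normal bundle of $\Delta$ is $T_{\widetilde X}$, and the Segre class of $S$ in $W$ is $[S] - S \cdot [S]$. By \cite[Proposition 6.1(a)]{Ful98},
\[ \tau = -\,p_i^*K_{\widetilde X} \cdot S - S^2 . \]
Since $H$ is nef, $p_i^*K_{\widetilde X} \cdot S \leq P_i \cdot S \leq V$. It therefore suffices to prove that $\tau \leq 2V$.

Choose an orthogonal basis $\xi, \eta, \theta, \gamma^1, \ldots, \gamma^{19+\ell}$ of $H^2(\widetilde X,\R)$ as follows. The classes $\xi$ and $\eta$ have square $1$ and span the real part of $H^{2,0} \oplus H^{0,2}$. The class $\theta$ is $H/\sqrt{H^2}$. The $\gamma^k$ have type $(1,1)$ and square $-1$. Use subscripts for pullbacks to $W$, and divide the cup product on $W$ by $\nu$. The K\"unneth decomposition of $[\Delta]$ gives
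\[ \tau = 2 + \xi_i \cdot \xi_j + \eta_i \cdot \eta_j + \theta_i \cdot \theta_j - \sum_k \gamma^k_i \cdot \gamma^k_j . \]
The form is positive definite on the real part of $H^{2,0}(W) \oplus H^{0,2}(W)$, so $\xi_i \cdot \xi_j$ and $\eta_i \cdot \eta_j$ are at most $1$. Next, $U_i = U_j = U$ and $t\,U \cdot \gamma^k = H \cdot \gamma^k = 0$. Thus $\gamma_i^k$ and $\gamma_j^k$ lie in the negative definite space $U^\perp \subset H^{1,1}(W,\R)$, and $|\gamma^k_i \cdot \gamma^k_j| \leq 1$. Finally, by \eqref{eq:hodge},
\[ \theta_i \cdot \theta_j \leq 2\,(\theta \cdot U)^2 = 2H^2/t^2 \leq V/9 . \]
Together with \eqref{eq:V}, this gives $\tau \leq 23 + \ell + V/9 \leq 5 + V + V/9 \leq 2V$, proving \eqref{eq:S2}.

\medskip
\textbf{Step 4: primitivity.} We claim that for all $i \neq j$,
\begin{equation}\label{eq:prim}
V \leq P_i \cdot P_j \qquad\text{and}\qquad V \leq \ol P^{\,2} \leq d^2\, P_i \cdot P_j .
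\end{equation}
Since $P_i \cdot \ol P = \ol P^{\,2} > 0$, the vectors $w_i = P_i - \ol P$ lie in $\ol P^{\perp}$. This space is Euclidean for the norm $|w|^2 = -w^2$, and
\[ |w_i|^2 = \ol P^{\,2} - V, \qquad |w_i - w_j|^2 = 2\,(P_i \cdot P_j - V). \]
This gives the two inequalities with $V$ on the left. As $\sum_k w_k = 0$, there are $k,l \in \Omega$ with $|w_k - w_l|^2 \geq 2(\ol P^{\,2} - V)$.

Consider the graph on $\Omega$ whose edges are the $G$-translates of $\{i,j\}$. Its connected components form a $G$-invariant partition, so it is connected by primitivity. Since $G$ acts by isometries, the triangle inequality gives $|w_k - w_l| \leq d\,|w_i - w_j|$. Hence $\ol P^{\,2} - V \leq d^2(P_i \cdot P_j - V)$, and \eqref{eq:prim} follows.

\medskip
\textbf{Step 5: the new unit class.} Let $U' := \ol P/\sqrt{\ol P^{\,2}}$. For $i \neq j$, let $M$ be the positive multiple of $P_i+P_j$ with $M^2 = 1$. By \eqref{eq:prim},
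\[ (P_i+P_j)^2 = 2V + 2P_i \cdot P_j \geq \max\bigl\{4V,\ 2\ol P^{\,2}/d^2\bigr\}. \]
It follows that $x := S_{ij} \cdot M$ and $y := U' \cdot M$ satisfy $0 \leq x \leq \sqrt V$ and $1 \leq y \leq \sqrt2\,d$. Applying Cauchy--Schwarz in $M^\perp$ and then \eqref{eq:S2}, we find
\[ S_{ij} \cdot U' \leq xy + \sqrt{x^2 - S_{ij}^2}\,\sqrt{y^2-1} \leq 3y\sqrt V \leq 5d\sqrt V . \]
Summing over $j$ and using \eqref{eq:S} gives $r(U') \leq 5d(d-1)\sqrt V$. Since $\lambda(\ol P) = \lambda(P)$, \eqref{eq:rP} and \eqref{eq:prim} give $\lambda(U') \leq \sqrt V$. Therefore
\[ \beta(U') = 1 + r(U') + \lambda(U') \leq 5d^2\sqrt V, \]
and the proposition follows from \eqref{eq:V}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bound}]
Let $f \colon X \dashrightarrow Y$ have degree $d \geq 2$. Replace $\C(Y)$ by a maximal proper subfield of $\C(X)$ containing it. This does not increase $d$, so we may assume that $f$ is indecomposable. Suppose that $m = m(X) > (5d)^{20}$, and put $B = 900\,d^{9/2}$. Since $5^{10} > 4 \cdot 900^2$,
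\[ \sqrt m > 4dB^2 > 1200\,d^5 . \]

Let $U$ be a unit class with $\beta(U) \geq B$. Then $t = \beta(U)/(300\,d^4)$ satisfies \eqref{eq:t}, and Proposition~\ref{prop:descent} gives a unit class $U'$ with
\[ \beta(U') \leq 5d^2\sqrt{3t\,\beta(U)} = \tfrac12\,\beta(U). \]
After finitely many repetitions we obtain a unit class $U$ with $\beta(U) < B$. We compare the degrees of this class on three kinds of prime divisors of $\C(X)$.

\begin{enumerate}
\item If $C$ is a curve on $X$, then Lemma~\ref{lem:degrees}(b) gives $\deg_C U > 2dB - 2B \geq dB$.
\item Suppose $e(\Gamma) > 1$. The value $t = 3\sqrt d$ satisfies \eqref{eq:t}, so Lemmas~\ref{lem:ram} and~\ref{lem:psef} give $\deg_\Gamma U \leq r(U) \leq B + 3\sqrt d \leq dB$.
\item Suppose $\Gamma$ lies over the same prime divisor $\Gamma_0$ of $\C(Y)$ as an exceptional prime divisor $E$. Both $\deg_\Gamma U$ and $\deg_E U$ are obtained from the degree of $U$ on $\Gamma_0$ by multiplying by a residue degree between $1$ and $d$. So $\deg_\Gamma U \leq d \deg_E U \leq dB$ by Lemma~\ref{lem:degrees}(c).
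\end{enumerate}

Now let $C$ be a curve on $X$, and let $\Gamma_0$ be the prime divisor of $\C(Y)$ below it. By (1) and (3), every prime divisor of $\C(X)$ above $\Gamma_0$ is a curve on $X$. By (1) and (2), all of these are unramified over $\Gamma_0$. Hence $\Gamma_0$ is unramified in the Galois closure $\C(Z)$, and so is $C$.

By purity of the branch locus, the normalization of $X$ in $\C(Z)$ is \'etale over $X$. Since $X$ is simply connected, $\C(Z) = \C(X)$. Thus $G$ is a nontrivial finite subgroup of $\Bir(X) = \Aut(X)$, contradicting Lemma~\ref{lem:aut}.
\end{proof}

\section{The degree of irrationality is not a derived invariant}\label{section:partners}

It remains to find lattices in one genus with very different minima. Fix an integer $n \geq 1$ and set $\delta = 4n^2+1$, which is not a square. For a positive divisor $c$ of $n^2$, let $\Lambda_{n,c}$ be the lattice with basis $v_1,v_2$ and Gram matrix
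\[ \begin{pmatrix} 2c & 1 \\ 1 & -2n^2/c \end{pmatrix}. \]
It is even, of signature $(1,1)$ and determinant $-\delta$, and it has no nonzero isotropic vector. Like every even lattice of signature $(1,1)$, it is the Picard lattice of a K3 surface \cite[Chapter 14, Corollary 3.1]{Huy16}.

\begin{lemma}\label{lem:genus}
If $ca^2$ divides $n^2$, then $\Lambda_{n,c}$ and $\Lambda_{n,ca^2}$ have isomorphic discriminant quadratic forms.
\end{lemma}

\begin{proof}
The vector $(v_1 - 2cv_2)/\delta$ lies in the dual of $\Lambda_{n,c}$ and has order $\delta$ in the discriminant group, so it is a generator. Its square is $-2c/\delta$. Since $a$ divides $n$, it is prime to $\delta$. Multiplying by $a$ therefore gives another generator, of square $-2ca^2/\delta$.
\end{proof}

The next computation rests on a lemma of Ankeny--Chowla--Hasse \cite{ACH65} about small norms in real quadratic orders, whose short proof we include.

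\begin{lemma}\label{lem:minimum}
Every nonzero $v \in \Lambda_{n,c}$ satisfies $|v^2| \geq 2\min\{c,\, n/c\}$. In particular, if $c^2 \leq n$, then the minimum of $|v^2|$ is $2c$.
\end{lemma}

\begin{proof}
Let $\omega = (1+\sqrt\delta)/2$, so that $\omega^2 = \omega + n^2$, and write $z'$ for the conjugate of $z \in \Z[\omega]$. We first show that if $0 < |zz'| < n$, then $z$ is an integer times a unit.

The element $\varepsilon = 2n+\sqrt\delta$ is a unit of norm $-1$, and $\varepsilon + \varepsilon^{-1} = 2\sqrt\delta$. After multiplying $z$ by a power of $\varepsilon$, we may assume that $\varepsilon^{-1} \leq |z/z'| \leq \varepsilon$. Writing $z = x + y\omega$, we get
\[ y^2\delta = (z-z')^2 \leq |zz'|\,(\varepsilon + \varepsilon^{-1} + 2) = 2\,|zz'|\,(\sqrt\delta+1). \]
If $y \neq 0$, then $|zz'| > (\sqrt\delta-1)/2 > n - \frac12$, which is impossible for an integer less than $n$. So $z$ is now an integer, as required.

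For $v = xv_1 + yv_2 \neq 0$, put $z = cx + y\omega$. Then $zz' = c^2x^2 + cxy - n^2y^2 = c\,v^2/2$. If $|zz'| \geq n$, then $|v^2| \geq 2n/c$. Otherwise $z$ is a unit times a nonzero integer $k$. Because $c$ divides $n^2$, the subgroup $\Z c + \Z\omega$ is an ideal of $\Z[\omega]$. It contains $z$, hence $k$, so $c$ divides $k$. Then $|zz'| = k^2 \geq c^2$ and $|v^2| \geq 2c$.
\end{proof}

\begin{lemma}\label{lem:upper}
A K3 surface $X$ with $\Pic X \cong \Lambda_{n,c}$ carries a primitive ample class $L$ with $L^2 = 2c$, and admits a finite morphism of degree $2c$ to $\P^2$. In particular, $2 \leq \irr(X) \leq 2c$.
\end{lemma}

\begin{proof}
The orthogonal complement of $v_1$ is generated by $v_1 - 2cv_2$, which has square $-2c\delta < -2$. So $v_1$ is orthogonal to no $(-2)$-class. After a sign change and reflections in $(-2)$-classes, it becomes an ample class $L$. By Proposition~\ref{prop:SD}, three general sections of $L$ define the required morphism. The lower bound holds because $X$ is not rational.
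\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $a_1 = 1$, and choose positive integers $a_2, \ldots, a_N$ with $2a_{k+1}^2 > (10a_k^2)^{20}$. Let $n = (a_1 \cdots a_N)^4$, and let $X_1$ be any K3 surface with $\Pic X_1 \cong \Lambda_{n,1}$. By Lemma~\ref{lem:genus} and Proposition~\ref{prop:partner}, it has Fourier--Mukai partners $X_k$ with $\Pic X_k \cong \Lambda_{n,a_k^2}$.

Lemma~\ref{lem:upper} gives $\irr(X_1) = 2$ and $2 \leq \irr(X_k) \leq 2a_k^2$. Since $a_k^4 \leq n$, Lemma~\ref{lem:minimum} gives $m(X_k) = 2a_k^2$. By Theorem~\ref{thm:bound},
\[ \bigl(5\irr(X_{k+1})\bigr)^{20} \geq 2a_{k+1}^2 > (10a_k^2)^{20} \geq \bigl(5\irr(X_k)\bigr)^{20}. \qedhere \]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dense}]
Choose $a$ with $2a^2 > (5N)^{20}$, put $c = (g-1)a^2$, and let $n$ be any positive multiple of $c^2$. By Lemma~\ref{lem:upper}, a K3 surface $X$ with $\Pic X \cong \Lambda_{n,g-1}$ defines a point $(X,L) \in \Fc_g$ and satisfies $\irr(X) \leq 2g-2$. As above, it has a partner $X'$ with $m(X') = 2c > (5N)^{20}$, so $\irr(X') > N$.

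The same holds at a very general point of the Noether--Lefschetz divisor through $(X,L)$, where the Picard lattice is again $\Lambda_{n,g-1}$. Different values of $n$ give different discriminants, hence different divisors. Infinitely many divisors are Zariski dense in the irreducible variety $\Fc_g$.
\end{proof}

\begin{example}
The discriminants used above are very large, but $\irr$ already fails to be a derived invariant in discriminant $145$. By Lemma~\ref{lem:genus} and Proposition~\ref{prop:partner}, there are partners $X$ and $X'$ with
\[ \Pic X \cong \Lambda_{6,1} = \begin{pmatrix} 2 & 1 \\ 1 & -72 \end{pmatrix} \qquad\text{and}\qquad \Pic X' \cong \Lambda_{6,4} = \begin{pmatrix} 8 & 1 \\ 1 & -18 \end{pmatrix}. \]
Here $\irr(X) = 2$, while $m(X') \geq 3$ by Lemma~\ref{lem:minimum}. Bejleri--Chen--Church--DeVleming \cite[Theorem 4.8]{BCCD26} show that a K3 surface has $\irr = 2$ exactly when its Picard lattice contains a class of square $2$ or a primitive copy of $\left(\begin{smallmatrix} 0 & 2 \\ 2 & 0 \end{smallmatrix}\right)$. Hence $\irr(X') \geq 3$.
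\end{example}

\begin{remark}
Our method does not decide whether partners of Picard rank one can have different degrees of irrationality, since such partners have the same value of $m$. It also gives no information in Picard rank at least five, where $m = 0$.
\end{remark}

\section{Pencils of curves on Fourier--Mukai partners}\label{section:pencils}

We close by showing that a large value of $m(X)$ also excludes pencils of curves of small gonality. Related comparisons between these invariants in Picard rank one appear in \cite[Chapter 3]{Bai24}.

We use the following consequence of the Castelnuovo--Severi inequality \cite[Proposition 2.4]{Poo07}. Let $C$ be a smooth projective geometrically integral curve over a perfect field $k$, with gonality $e$ over $\ol k$. Then for some divisor $e'$ of $e$, there is a $k$-morphism of degree $e/e'$ from $C$ to a curve of genus at most $(e'-1)^2$.

\begin{proposition}\label{prop:fibering}
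If a K3 surface $X$ has fibering gonality $e$, then $m(X) \leq (10e^2)^{20}$.
\end{proposition}

\begin{proof}
We may assume that $m(X) > 0$. Let $X' \to \P^1$ be a fibration on a model of $X$ whose generic fiber $C$, a curve over $k = \C(\P^1)$, has gonality $e$ over $\ol k$. Let $\gamma$ be the genus of $C$. Since $X$ is not uniruled, $\gamma \geq 1$. If $\gamma = 1$, then $K_{X'}$ has degree zero on the fibers. All exceptional curves are then vertical, so the fibration descends to $X$ and gives a nonzero isotropic class. Hence $\gamma \geq 2$.

Take $e'$ as above. If $e' < e$, then $X$ admits a rational map of degree $e/e' \geq 2$ to a surface. If $e' = e$, then $\gamma \leq (e-1)^2$. In this case two independent sections of $K_C$ define a map $X \dashrightarrow \P^1 \times \P^1$ whose degree lies between $2$ and $2\gamma - 2$. Either way, Theorem~\ref{thm:bound} applies with some $d \leq 2e^2$.
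\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fibering}]
Let $n = a^4$, and take partners $X$ and $X'$ with Picard lattices $\Lambda_{n,1}$ and $\Lambda_{n,a^2}$. By Lemma~\ref{lem:upper}, $X$ is a double cover of $\P^2$, and a general pencil of lines pulls back to a pencil of curves of genus two. Both invariants of $X$ are therefore at most $2$.

On the other hand, $m(X') = 2a^2$. By Proposition~\ref{prop:fibering}, the fibering gonality of $X'$ exceeds $N+1$ once $a$ is large. A curve of genus $\gamma$ has gonality at most $\gamma+1$, so the Konno invariant of $X'$ then exceeds $N$.
\end{proof}

\begin{thebibliography}{BDELU17}

\bibitem[ACH65]{ACH65} N.~C. Ankeny, S. Chowla, and H. Hasse, \emph{On the class-number of the maximal real subfield of a cyclotomic field}, J. Reine Angew. Math. \textbf{217} (1965), 217--220.

\bibitem[Bai24]{Bai24} C. Bai, \emph{Hodge theory, algebraic cycles of hyper-K\"ahler manifolds}, Ph.D. thesis, arXiv:2407.19488.

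\bibitem[BCCD26]{BCCD26} D. Bejleri, N. Chen, B. Church, and K. DeVleming, \emph{Irrationality and Noether--Lefschetz loci in the moduli space of K3 surfaces}, arXiv:2611.14294.

\bibitem[BDELU17]{BDELU17} F. Bastianelli, P. De Poi, L. Ein, R. Lazarsfeld, and B. Ullery, \emph{Measures of irrationality for hypersurfaces of large degree}, Compos. Math. \textbf{153} (2017), 2368--2393.

\bibitem[BFJ08]{BFJ08} S. Boucksom, C. Favre, and M. Jonsson, \emph{Degree growth of meromorphic surface maps}, Duke Math. J. \textbf{141} (2008), 519--538.

\bibitem[Can11]{Can11} S. Cantat, \emph{Sur les groupes de transformations birationnelles des surfaces}, Ann. of Math. (2) \textbf{174} (2011), 299--340.

\bibitem[CM25]{CM25} N. Chen and O. Martin, \emph{A primer on measures of irrationality}, arXiv:2509.03783.

\bibitem[EL20]{EL20} L. Ein and R. Lazarsfeld, \emph{The Konno invariant of some algebraic varieties}, Eur. J. Math. \textbf{6} (2020), 420--429.

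\bibitem[Ful98]{Ful98} W. Fulton, \emph{Intersection theory}, second ed., Springer, 1998.

\bibitem[HLOY04]{HLOY04} S. Hosono, B.~H. Lian, K. Oguiso, and S.-T. Yau, \emph{Fourier--Mukai number of a K3 surface}, Algebraic structures and moduli spaces, CRM Proc. Lecture Notes, vol.~38, Amer. Math. Soc., 2004, pp.~177--192.

\bibitem[Huy16]{Huy16} D. Huybrechts, \emph{Lectures on K3 surfaces}, Cambridge University Press, 2016.

\bibitem[Kul99]{Kul99} Vik.~S. Kulikov, \emph{On Chisini's conjecture}, Izv. Math. \textbf{63} (1999), 1139--1170.

\bibitem[MR25]{MR25} F. Moretti and A. Rojas, \emph{On the degree of irrationality of low genus K3 surfaces}, J. Inst. Math. Jussieu \textbf{24} (2025), 627--662.

\bibitem[Muk87]{Muk87} S. Mukai, \emph{On the moduli space of bundles on K3 surfaces I}, Vector bundles on algebraic varieties (Bombay, 1984), Oxford University Press, 1987, pp.~341--413.

\bibitem[Nik79]{Nik79} V.~V. Nikulin, \emph{Integral symmetric bilinear forms and some of their applications}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{43} (1979), 111--177.

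\bibitem[Ogu02]{Ogu02} K. Oguiso, \emph{K3 surfaces via almost-primes}, Math. Res. Lett. \textbf{9} (2002), 47--63.

\bibitem[Orl97]{Orl97} D. Orlov, \emph{Equivalences of derived categories and K3 surfaces}, J. Math. Sci. (New York) \textbf{84} (1997), 1361--1381.

\bibitem[Poo07]{Poo07} B. Poonen, \emph{Gonality of modular curves in characteristic $p$}, Math. Res. Lett. \textbf{14} (2007), 691--701.

\bibitem[SD74]{SD74} B. Saint-Donat, \emph{Projective models of K-3 surfaces}, Amer. J. Math. \textbf{96} (1974), 602--639.

\bibitem[Sta17]{Sta17} D. Stapleton, \emph{The degree of irrationality of very general hypersurfaces in some homogeneous spaces}, Ph.D. thesis, Stony Brook University, 2017.

\end{thebibliography}

\end{document}
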